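\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\s}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\bs}{\backslash}
\newcommand{\CE}{\mathcal E}
\newcommand{\CO}{\mathcal O}
\newcommand{\CY}{\mathcal Y}
\newcommand{\sca}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\renewcommand{\Re}{\operatorname{Re}}
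\newcommand{\prf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\square$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Holomorphic torsion with arbitrary coefficients\\ and closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

Fried \cite{F86} proved that the analytic torsion of a closed hyperbolic manifold can be read off from a zeta function of its closed geodesics. In \cite{F88} he found a counterpart for the holomorphic torsion \cite{RS} of complex hyperbolic manifolds. For the de Rham complex, the passage to higher rank was begun by Moscovici and Stanton \cite{MS91} and completed by Shen \cite{Sh18}: for acyclic unitary coefficients the Ruelle zeta function is regular at zero, and its value there is the square of the torsion.

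Less is known for the Dolbeault complex of a compact Hermitian locally symmetric space $\Ga\bs G/K$. Deitmar \cite{D11} treats all $G$, with neat $\Ga$ and flat unitary coefficients. The leading coefficient of his zeta function at zero is the quotient $T/T^{(2)}$ of torsion and $L^2$-torsion, times a constant formed from vanishing orders of Selberg zeta functions. An extension to homogeneous bundles is announced, without proof, in \cite{D96}. Moscovici and Stanton \cite{MS18} admit homogeneous bundles under three conditions. The group has only one class of cuspidal maximal parabolic subgroups, the parameter of the bundle is regular and integral, and a certain Ansatz holds. Frahm's appendix to their paper shows that the Ansatz holds in rank one and fails for some groups. They ask whether Bismut's formula for orbital integrals leads to a canonical zeta function which needs neither the Ansatz nor a compactification of $G/K$.

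We answer this question. Let $G/K$ be any Hermitian symmetric space of the noncompact type and $\Ga$ any uniform lattice, possibly with torsion. Take any irreducible homogeneous holomorphic bundle, twisted by any finite dimensional representation of $\Ga$, unitary or not. We write down a zeta function $Z(s)$ of the closed geodesics, continue it meromorphically to $\C$, and compute its leading term at zero (Theorem \ref{main}). We then prove the holomorphic analogue of Shen's theorem (Theorem \ref{acyclic}): if the Laplacians are invertible, which for unitary twists means that the bundle is acyclic, then
$$
Z(0)=\frac{T}{T^{(2)}},
$$
with no further constant. On a manifold an acyclic bundle has singular parameter, so this case lies outside the range of \cite{MS18}.

The method is as follows. The alternating sum of bundles which defines the torsion is split into virtual bundles $V_\be$, one for each positive noncompact root $\be$. Such a sum over roots also appears in K\"ohler's computation of the torsion of the compact dual \cite{Ko}. We evaluate the heat trace of each $V_\be$ by Bismut's formula \cite{Bi}. It turns out that the determinant of $V_\be$ is a Selberg zeta function, up to an explicit factor. The use of virtual bundles to continue zeta functions goes back to \cite{BO,MS91,Sh18}. For non-unitary twists see \cite{Mu,Sh20,D22}.

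To remove the constant, one must show that zeros and poles of these Selberg zeta functions cancel in the right way. In the de Rham case Shen uses the classification of unitary representations with the infinitesimal character of the trivial representation. That tool does not apply to singular parameters, and a single representation can contribute to the individual orders without contributing to cohomology. We prove the cancellation by a homological argument which does not use unitarity. It rests on periodicity over a hypersurface and a variant of Hochster's $\theta$-invariant \cite{Ei,Ho}.

\section{Notation}

Let $G$ be a connected semisimple Lie group with finite center and no compact factors, and let $K$ be a maximal compact subgroup. Assume that $X=G/K$ is Hermitian, of complex dimension $n$. Lie algebras are complexified unless they carry a subscript $0$. Write $\g=\fk\oplus\p$ and $\p=\p_+\oplus\p_-$, where $\p_+$ is the holomorphic tangent space. Fix an invariant symmetric form which is positive on $\p_0$ and negative on $\fk_0$. It gives the metric of $X$ and the Casimir element $C$.

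Let $\ft$ be the Lie algebra of a maximal torus of $K$. The form identifies $\ft$ with $\ft^*$ and gives a bilinear form $\sca{\cdot,\cdot}$ on both. Choose positive roots $\Phi^+=\Phi_c^+\cup\Phi_n^+$, where $\Phi_n^+$ is the set of roots in $\p_+$. The half sums are $\rho=\rho_c+\rho_n$. Let $W_K$ be the Weyl group of $K$, with sign character $\epsilon$.

Fix an irreducible representation $\tau$ of $K$, with highest weight $\eta$. Put
$$
\la=\eta+\rho,\qquad \phi=C+|\rho|^2-|\la|^2,\qquad
\nu_\be=\frac{\sca{\la,\be}}{|\be|}\quad(\be\in\Phi_n^+).
$$
No compact root is orthogonal to $\la$. We call $\be\in\Phi_n^+$ \emph{singular} if $\nu_\be=0$.

Fix also a discrete cocompact subgroup $\Ga\subset G$ and a finite dimensional complex representation $(\omega,V_\omega)$ of $\Ga$. For a finite dimensional $K$-module $V$, let $\Delta_V$ be the elliptic operator $-\phi$ on the smooth functions $f:G\to V\otimes V_\omega$ with $f(\ga gk)=(k^{-1}\otimes\omega(\ga))f(g)$. For $V=\wedge^q\p_+\otimes\tau$ these functions are the $(0,q)$-forms on the orbifold $X_\Ga=\Ga\bs X$ with values in the holomorphic bundle $E$ defined by $\tau$ and $\omega$. By \cite{OO}, the operator $\Delta_V$ then equals
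$$
\Delta_q=2(\bar\partial\bar\partial^*+\bar\partial^*\bar\partial).
$$
Here $\bar\partial^*$ is the adjoint formed on $X$ and pushed down to $X_\Ga$. If $\omega$ is unitary, it is the adjoint on $X_\Ga$.

We use the standard spectral theory of these operators, see \cite{Mu,Sh20}. The spectrum is discrete and the generalized eigenspaces are finite dimensional. The heat trace is the sum over the eigenvalues and has an asymptotic expansion at $t=0$. The determinant, given for $z\gg0$ by
\begin{equation}\label{det}
\log\det(\Delta_V+z)=-\frac{d}{dw}\Big|_{w=0}\frac1{\Ga(w)}\int_0^\infty t^{w-1}e^{-tz}\tr e^{-t\Delta_V}\,dt,
\end{equation}
extends to an entire function. Its order at $z$ is the dimension of the generalized kernel of $\Delta_V+z$. Traces, dimensions and determinants are extended to virtual $K$-modules in the usual way.

For a character $e^\xi$ of the torus, let $[e^\xi]$ be the virtual $K$-module with character
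$$
\sum_{w\in W_K}\epsilon(w)\,e^{w(\xi+\rho_c)-\rho_c}\Big/\prod_{\al\in\Phi_c^+}(1-e^{-\al}).
$$
It is zero or, up to sign, irreducible. We extend $[\,\cdot\,]$ additively. For $\be\in\Phi_n^+$ set
$$
V_\be=\Big[e^{\eta+\be}\prod_{\al\in\Phi_n^+,\ \al\ne\be}(1-e^\al)\Big].
$$
Since $W_K$ permutes $\Phi_n^+$, the character of $V_\be$ is
\begin{equation}\label{char}
\tr_{V_\be}(x)=
\frac{\sum_{w\in W_K}\epsilon(w)\,x^{w\la-\rho+w\be}\prod_{\al\in\Phi_n^+,\,\al\ne w\be}(1-x^\al)}
{\prod_{\al\in\Phi_c^+}(1-x^{-\al})}.
\end{equation}

\begin{lemma}\label{split}
We have $\sum_q q(-1)^{q+1}\wedge^q\p_+\otimes\tau=\sum_{\be\in\Phi_n^+}V_\be$.
\end{lemma}

\prf Differentiate $\sum_q(-y)^q\wedge^q\p_+=\prod_{\al\in\Phi_n^+}(1-ye^\al)$ at $y=1$ and multiply by $-e^\eta$. Then apply $[\,\cdot\,]$, which commutes with multiplication by characters of $K$. \qed

Each $\ga\in\Ga$ is conjugate in $G$ to an element $e^ak$ with $a\in\p_0$, $k\in K$ and $\Ad(k)a=a$. When working in $G$ we replace $\ga$ by this element. The number $l_\ga=|a|$ is the length of the closed geodesics in the class $[\ga]$. We call $\ga$ \emph{elliptic} if $a=0$, that is, if $\ga$ has finite order. Only finitely many classes have length below a given bound.

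Centralizers are indicated by subscripts, so $\g_\ga=\fk_\ga\oplus\p_\ga\subset\g_a$. Let $\s_0$ be maximal abelian in $\fk_{\ga,0}$. After conjugating by $K$ we may assume $k\in\exp\ft_0$ and $\s\subset\ft$. Put
$$
d_\ga=\dim\ft-\dim\s,\qquad \Psi=\{\al\in\Phi^+: k^\al=1,\ \al|_\s=0\}.
$$

\begin{lemma}\label{normal}
We have $|\Psi\cap\Phi_n^+|-|\Psi\cap\Phi_c^+|=d_\ga$, and $d_\ga=0$ if and only if $\ga$ is elliptic. If $d_\ga=1$, then $\Psi$ consists of one noncompact root $b=b_\ga$, we have $\s=\ker b$, and $a\in\g_b\oplus\g_{-b}$.
\end{lemma}

\prf Let $\g'=\fk'\oplus\p'$ be the joint centralizer of $k$ and $\s$. It contains $\ft$ and $a$, and its roots are $\pm\Psi$. By maximality $\fk'_a=\s$. The space $[\p'_a,\p'_a]$ lies in $\s$ and is orthogonal to $\s$, so it is zero. Thus $\g'_a$ is abelian, hence a Cartan subalgebra, and $\dim\p'_a=d_\ga$. In particular $d_\ga>0$ if $a\ne0$. If $a=0$, then $\s=\ft$.

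The map $\ad a$ is an isomorphism $\fk'/\fk'_a\to\p'/\p'_a$. Hence $d_\ga+2|\Psi\cap\Phi_c^+|=2|\Psi\cap\Phi_n^+|-d_\ga$. If $d_\ga=1$, at most one positive root vanishes on $\s$, and the last assertion follows. \qed

Let $\CE(\Ga)$ be the set of conjugacy classes in $\Ga$ with $d_\ga=1$. Haar measures on $G$ and $G_\ga$ are normalized so that $K$ and $K_\ga$ have volume one and the quotients carry their Riemannian measures.

\section{Meromorphic continuation}

\subsection{The zeta functions}

Suppose $d_\ga\le1$. If $d_\ga=1$, put $\tilde a=l_\ga b/|b|\in i\ft_0$. If $d_\ga=0$, put $\tilde a=0$. Let $\tilde\ga=ke^{\tilde a}$, an element of the complexified torus. For $d_\ga=1$, a Cayley transform in the $\mathfrak{sl}_2$ of the root $b$ fixes $\s$, commutes with $\Ad k$ and takes $a$ to $\tilde a$. So in both cases the positive roots of $\g_\ga$ may be identified with
$$
\Phi_\ga^+=\{\al\in\Phi^+:\tilde\ga^\al=1\}.
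$$
Let $\varpi_\ga$ be their product, $\rho_\ga$ their half sum and $W_\ga$ their Weyl group. Write $\varpi_\ga=\varpi'_\ga\varpi''_\ga$, where $\varpi'_\ga$ collects the roots in $\fk_\ga$ and $\varpi''_\ga$ those in $\p_\ga$. Put $n_\ga=\deg\varpi''_\ga$, and let $\rho'_\ga$ and $W'_\ga$ belong to $\fk_\ga$.

Now let $[\ga]\in\CE(\Ga)$. Then $G_\ga/K_\ga$ is the product of a line and a symmetric space of dimension $2n_\ga$. The Euler form of the second factor is its volume form times
$$
e_\ga=\frac{(-1)^{n_\ga}\,|W_\ga|\,\varpi_\ga(\rho_\ga)}{(2\pi)^{n_\ga}\,|W'_\ga|\,\varpi'_\ga(\rho'_\ga)}.
$$
We set
$$
\ind(\ga)=\frac{e_\ga\vol(\Ga_\ga\bs G_\ga)}{l_\ga},\qquad
D_\ga=e^{\rho(\tilde a)}\prod_{\al\in\Phi^+\setminus\Phi_\ga^+}(1-\tilde\ga^{-\al}).
$$
For torsion-free $\Ga$, the number $\ind(\ga)$ is the Fuller index of the family of closed geodesics in $[\ga]$, see \cite{Sh18}. Note that $|D_\ga|^2=|\det(1-\ga\mid\g/\g_\ga)|$. For $\be\in\Phi_n^+$ define
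$$
\Theta_\be(\ga)=\frac1{|W_\ga|\,\varpi_\ga(\rho_\ga)\,D_\ga}
\sum_{w\in W_K,\ w\be=b_\ga}\epsilon(w)\,\varpi_\ga(w\la)\,k^{w\la-\rho}.
$$
Proposition \ref{hyp} will show that this number does not depend on the choices made.

For $j\in\Z$ let $\chi_{\be,j}\in\Z$ be the Euler characteristic of the Dolbeault complex of $X_\Ga$ with coefficients given by $[e^{\eta+j\be}]$ and $\omega$. Thus $\chi_{\be,0}=\chi(X_\Ga,E)$. Let $N_\be(s)$ be the virtual dimension of the generalized kernel of $\Delta_{V_\be}+s^2-\nu_\be^2$.

\begin{theorem}\label{selberg}
For $\be\in\Phi_n^+$, the series in
$$
Z_\be(s)=\exp\Big(-\sum_{[\ga]\in\CE(\Ga)}\ind(\ga)\,\tr\omega(\ga)\,\Theta_\be(\ga)\,e^{-sl_\ga}\Big)
$$
converges absolutely for $\Re s\gg0$, and $Z_\be$ extends to a meromorphic function on $\C$. Its order at $s$ is
$$
\kappa(s)N_\be(s)+\sum_{\substack{j\le0\\ \nu_\be+j|\be|=s}}\chi_{\be,j}
-\sum_{\substack{j\ge1\\ \nu_\be+j|\be|=-s}}\chi_{\be,j},
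$$
where $\kappa(0)=2$ and $\kappa(s)=1$ for $s\ne0$.
\end{theorem}

The proof occupies the rest of this section.

\subsection{Orbital integrals}

Let $\CO_\ga(V,t)$ be the orbital integral at $\ga$ of the pointwise trace of the kernel of $e^{t\phi}$ on the bundle $G\times_KV$ over $X$. This kernel is bounded by $ct^{-n}e^{ct-d(x,y)^2/ct}$ for some $c>0$. Both $\|\omega(\ga)\|$ and the number of lattice points grow at most exponentially with the displacement. So the kernel can be summed over $\Ga$, and this gives the trace formula
\begin{equation}\label{trace}
\tr e^{-t\Delta_V}=\sum_{[\ga]}\vol(\Ga_\ga\bs G_\ga)\,\tr\omega(\ga)\,\CO_\ga(V,t).
\end{equation}
The same bounds show that for $t\ge1$ the sum of the absolute values of the terms is $O(e^{c't})$ for some $c'$.

Bismut's formula \cite[Theorem 6.1.1]{Bi}, see also \cite[Section 2]{BS}, reads
\begin{equation}\label{bismut}
\CO_\ga(V,t)=\frac{e^{-t|\la|^2-l_\ga^2/4t}}{(4\pi t)^{\dim\g_\ga/2}}
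\int_{i\fk_{\ga,0}}J_\ga(H)\,\tr_V(ke^H)\,e^{-|H|^2/4t}\,dH.
\end{equation}
Here $J_\ga$ is the $K_\ga$-invariant real analytic function with $J_\ga(0)>0$ and
$$
J_\ga(H)^2=\frac1{|\det(1-\ga\mid\g/\g_\ga)|}\cdot
\frac{\det(S(H)\mid\fk_\ga)}{\det(S(H)\mid\p_\ga)}\cdot
\frac{\det(1-ke^H\mid\fk_a/\fk_\ga)}{\det(1-ke^H\mid\p_a/\p_\ga)},
$$
where $S(H)=\sinh(\ad H/2)/(\ad H/2)$.

We need two integration formulas. The first is Weyl's formula for an invariant function $f$:
\begin{equation}\label{weyl}
\int_{i\fk_{\ga,0}}f\,dH=\frac{(2\pi)^{\deg\varpi'_\ga}}{|W'_\ga|\,\varpi'_\ga(\rho'_\ga)}\int_{i\s_0}f\,(\varpi'_\ga)^2\,dH.
\end{equation}
The second holds for a harmonic polynomial $p$ on $\R^r$, homogeneous of degree $d$, and a complex linear form $\xi$:
\begin{equation}\label{gauss}
(4\pi t)^{-r/2-d}\int_{\R^r}p(H)\,e^{\xi(H)-|H|^2/4t}\,dH=(2\pi)^{-d}\,p(\xi)\,e^{t\sca{\xi,\xi}}.
\end{equation}
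It applies to $p=\varpi_\ga$, which is harmonic.

\begin{lemma}\label{J}
Let $d_\ga\le1$ and put
$$
R(x)=\prod_{\al\in\Phi_n^+\setminus\Psi}(1-x^\al)\Big/\prod_{\al\in\Phi_c^+}(1-x^{-\al}).
$$
There is a constant $c_\ga$ such that for generic $H\in i\s_0$,
$$
J_\ga(H)\,R(ke^H)=c_\ga\,e^{\rho(H)}\,\varpi''_\ga(H)/\varpi'_\ga(H).
$$
If $d_\ga=1$, then $c_\ga=(-1)^{n_\ga}/D_\ga$.
\end{lemma}

\prf Put $x=ke^H$. For a subspace $U\subset\g$ stable under $k$ and $\s$, let $\delta(U)$ be the determinant of $1-x$ on the sum of the nonzero weight spaces of $\s$ in $U$. The zero weight space in $\g_a$ is $\s+\C a$, which lies in $\g_\ga$. A pair $\pm\al$ of roots of $\g_\ga$ contributes $-(1-x^\al)(1-x^{-\al})/\al(H)^2$ to $\det S(H)$. Therefore
$$
J_\ga(H)^2=\frac{\pm1}{|\det(1-\ga\mid\g/\g_\ga)|}
\Big(\frac{\varpi''_\ga(H)}{\varpi'_\ga(H)}\Big)^2\,\frac{\delta(\fk_a)}{\delta(\p_a)}.
$$
The isomorphism $\ad a:\fk/\fk_a\to\p/\p_a$ commutes with $x$. Hence
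$$
\delta(\fk_a)/\delta(\p_a)=\delta(\fk)/\delta(\p)=\pm x^{2\rho}R(x)^{-2}.
$$
Taking square roots gives the identity. For $d_\ga=1$ it also gives $|c_\ga D_\ga|=1$.

It remains to find the argument of $c_\ga D_\ga$. The identity extends analytically to small generic $H\in\s_0$. For such $H$, the number $x^\al$ has modulus one, and it differs from $1$ unless $\al=\pm b$. For $r\ge0$ put
$$
P(r)=\prod_{\al\in\Phi^+,\ \al\ne b}\big(1-x^{-\al}e^{-r\al(\tilde a)}\big).
$$
We claim that the argument of $P(r)$ does not depend on $r$. The factors with $\al\perp b$ are constant. The others come in pairs $\al$, $\pm s_b\al$, where $s_b$ is the reflection in $b$. Put $y=x^\al=x^{s_b\al}$ and $h=r\al(\tilde a)$. According to the sign, the product of a pair is $y^{-1}(y+y^{-1}-2\cosh h)$ or $|1-ye^{-h}|^2$. This proves the claim.

Now $R(x)P(0)=\prod_{\al\in\Phi_n^+,\,\al\ne b}|1-x^\al|^2>0$, so $R(x)P(1)>0$. Letting $H\to0$ in $\s_0$ we get
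$$
c_\ga D_\ga=J_\ga(0)\,e^{\rho(\tilde a)}\,(1-e^{-b(\tilde a)})\,\lim\frac{R(x)P(1)}{\varpi''_\ga(H)^2}.
$$
Roots are imaginary on $\s_0$, so this number has the sign $(-1)^{n_\ga}$. \qed

\begin{proposition}\label{hyp}
If $d_\ga\ge2$, then $\CO_\ga(V_\be,t)=0$. If $d_\ga=1$, then
$$
\vol(\Ga_\ga\bs G_\ga)\,\CO_\ga(V_\be,t)
=l_\ga\ind(\ga)\,\Theta_\be(\ga)\,\frac{e^{-l_\ga^2/4t-t\nu_\be^2}}{\sqrt{4\pi t}}.
$$
\end{proposition}

\prf Let $x$ be a generic point of $k\exp\s$. The positive roots with $x^\al=1$ are those in $\Psi$. As a function on the complex torus, the denominator of (\ref{char}) vanishes at $x$ to order exactly $|\Psi\cap\Phi_c^+|$. The numerator vanishes to order at least $|\Psi\cap\Phi_n^+|-1$. If $d_\ga\ge2$, Lemma \ref{normal} gives $\tr_{V_\be}(x)=0$. The first claim follows from (\ref{bismut}) and (\ref{weyl}).

If $d_\ga=1$, only the terms with $w\be=b$ survive in (\ref{char}). By Lemma \ref{J},
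$$
J_\ga(H)\,\tr_{V_\be}(ke^H)\,\varpi'_\ga(H)^2
=\frac{(-1)^{n_\ga}}{D_\ga}\,\varpi_\ga(H)\sum_{w\be=b}\epsilon(w)\,k^{w\la-\rho}\,e^{w\la(H)}.
$$
We have $\dim\g_\ga=1+\dim\s+2\deg\varpi_\ga$. For $w\be=b$, the restriction of $w\la$ to $\s$ has squared norm $|\la|^2-\nu_\be^2$. Now (\ref{bismut}), (\ref{weyl}) and (\ref{gauss}) give the second claim. \qed

\subsection{The elliptic terms}

Let $\theta_\be(t)$ be the sum of the elliptic terms in (\ref{trace}) for $V=V_\be$, the identity included. We fix $\be$ and write $v=\nu_\be+u|\be|$ for a complex variable $u$, so that
$$
\sca{\la+u\be,\la+u\be}-|\la|^2=v^2-\nu_\be^2.
$$

\begin{proposition}\label{ell}
There is a finite sum $Q(u)$ of functions $e^{i\vartheta u}q(u)$, with $0\le\vartheta<2\pi$ and $q$ a polynomial, such that $Q(j)=\chi_{\be,j}$ for all $j\in\Z$ and
$$
\theta_\be(t)=\int_{\Re u=1/2}\frac{Q(u)}{1-e^{2\pi iu}}\,e^{t(v^2-\nu_\be^2)}\,du.
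$$
The line is oriented upwards.
\end{proposition}

\prf Put $U_j=[e^{\eta+j\be}]\otimes\sum_q(-1)^q\wedge^q\p_+$. Let $\ga=k$ be elliptic. The characters of $V_\be$ and $U_j$ both have the form
$$
R(x)\sum_{w\in W_K}\epsilon(w)\,x^{w\la-\rho}F(x^{w\be}),
$$
with $F(y)=y/(1-y)$ and $F(y)=y^j$ respectively. Apply Lemma \ref{J} and (\ref{weyl}), and substitute $wH$ for $H$ in the term of $w$. The elliptic part of (\ref{trace}) becomes a finite linear combination, with coefficients independent of $F$ and $t$, of the integrals
$$
\frac{e^{-t|\la|^2}}{(4\pi t)^{\dim\ft/2+\deg p}}
\int_{i\ft_0}p(H)\,F(e^{i\vartheta+\be(H)})\,e^{\la(H)-|H|^2/4t}\,dH.
$$
Here $p(H)=\varpi_\ga(wH)$ and $e^{i\vartheta}=k^{w\be}$ with $0\le\vartheta<2\pi$. If $\vartheta=0$, then $w\be\in\Phi_\ga^+$, so $\be$ divides $p$. Hence each integral converges.

If $F(e^{i\vartheta+\be(H)})$ is replaced by $e^{u(i\vartheta+\be(H))}$, then by (\ref{gauss}) the expression equals
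$$
(2\pi)^{-\deg p}\,e^{i\vartheta u}\,p(\la+u\be)\,e^{t(v^2-\nu_\be^2)}.
$$
Define $Q(u)e^{t(v^2-\nu_\be^2)}$ to be the corresponding linear combination. For real $y$ and $0<\vartheta<2\pi$ the residue theorem gives
$$
\frac{e^{i\vartheta+y}}{1-e^{i\vartheta+y}}=\int_{\Re u=1/2}\frac{e^{u(i\vartheta+y)}}{1-e^{2\pi iu}}\,du.
$$
Inserting this gives the asserted formula for the terms with $\vartheta>0$. For the terms with $\vartheta=0$, let $\vartheta\downarrow0$. Dominated convergence applies in $H$ because $\be$ divides $p$, and in $u$ because of the Gaussian factor.

If $\ga$ is not elliptic, then $\Psi$ contains a noncompact root. So $\tr_{U_j}$ vanishes on $k\exp\s$, and $\CO_\ga(U_j,t)=0$. Thus
$$
\tr e^{-t\Delta_{U_j}}=Q(j)\,e^{t(|\la+j\be|^2-|\la|^2)}.
$$
On the other hand, $\Delta_{U_j}+|\la+j\be|^2-|\la|^2$ is the Laplacian of the Dolbeault complex with coefficients $[e^{\eta+j\be}]$ and $\omega$. That complex is exact on the generalized eigenspaces of nonzero eigenvalues. So the alternating heat trace of its Laplacian is $\chi_{\be,j}$, and $Q(j)=\chi_{\be,j}$. \qed

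\subsection{The determinant formula}

We can now prove Theorem \ref{selberg}. Abbreviate $A(\ga)=\ind(\ga)\tr\omega(\ga)\Theta_\be(\ga)$. By (\ref{trace}) and Proposition \ref{hyp},
\begin{equation}\label{heat}
\tr e^{-t\Delta_{V_\be}}=\theta_\be(t)+\frac{e^{-t\nu_\be^2}}{\sqrt{4\pi t}}\sum_{[\ga]\in\CE(\Ga)}l_\ga A(\ga)\,e^{-l_\ga^2/4t}.
\end{equation}
The bound stated after (\ref{trace}), taken at $t=L$, shows that $\sum_{l_\ga\le L}|A(\ga)|$ grows at most exponentially in $L$. So the series for $\log Z_\be$ converges absolutely in a half plane, and the last term of (\ref{heat}) is $O(e^{-c/t})$ as $t\to0$.

Consequently we may define $\mathcal D_\be(z)$ for $z\gg0$ by the right hand side of (\ref{det}), exponentiated, with $\theta_\be$ in place of the heat trace. Since
$$
\int_0^\infty\frac{e^{-l^2/4t-ts^2}}{\sqrt{4\pi t}}\,\frac{dt}t=\frac{e^{-sl}}l,
$$
we obtain for $s\gg0$
\begin{equation}\label{detformula}
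Z_\be(s)=\frac{\det(\Delta_{V_\be}+s^2-\nu_\be^2)}{\mathcal D_\be(s^2-\nu_\be^2)}.
\end{equation}
The numerator is meromorphic on $\C$, of order $\kappa(s)N_\be(s)$ at $s$.

To continue the denominator, put $\Lambda(z)=\log\mathcal D_\be(z-\nu_\be^2)$ and $g(u)=Q(u)/(1-e^{2\pi iu})$. The function $g$ grows at most polynomially on $\Re u=1/2$. By Proposition \ref{ell}, for large $N$,
$$
\Lambda^{(N+1)}(z)=(-1)^NN!\int_{\Re u=1/2}\frac{g(u)\,du}{(z-v^2)^{N+1}}.
$$
Fix $z_0\gg0$ and integrate $N$ times. It follows that $\frac d{ds}\Lambda(s^2)$ differs by a polynomial from
$$
\int_{\Re u=1/2}g(u)\Big(\frac{z_0-s^2}{z_0-v^2}\Big)^N\Big(\frac1{s-v}+\frac1{s+v}\Big)du.
$$
This is a sum of two Cauchy integrals. When $s$ moves to the left across the line $\Re s=\nu_\be+|\be|/2$, the first acquires the additional term
$$
\frac{2\pi i}{|\be|}\,g\Big(\frac{s-\nu_\be}{|\be|}\Big).
$$
When $s$ moves to the left across $\Re s=-\nu_\be-|\be|/2$, the second acquires
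$$
\frac{2\pi i}{|\be|}\,g\Big(\frac{-s-\nu_\be}{|\be|}\Big).
$$
So $\frac d{ds}\Lambda(s^2)$ is meromorphic on $\C$, with simple poles. The first term gives the residue $-Q(j)$ at $s=\nu_\be+j|\be|$ for $j\le0$. The second gives the residue $Q(j)$ at $s=-\nu_\be-j|\be|$ for $j\ge1$. These residues are integers. Hence $\mathcal D_\be(s^2-\nu_\be^2)$ is meromorphic on $\C$, and (\ref{detformula}) gives the theorem. \qed

\section{A vanishing theorem}

This section is algebraic and does not involve $\Ga$. For $\be\in\Phi_n^+$, let $\bar\be$ be the projection of $\be$ to the orthogonal complement of the singular roots. If $\be$ is not singular, then $\sca{\la,\bar\be}=\sca{\la,\be}\ne0$. Call two nonsingular roots $\be,\be'\in\Phi_n^+$ \emph{equivalent} if $\bar\be$ and $\bar\be'$ are proportional. A singular root is equivalent only to itself.

\begin{lemma}\label{roots}
The singular roots are pairwise orthogonal. The number $|\sca{\la,\be^\vee}|$ depends only on the equivalence class of $\be$.
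\end{lemma}

\prf Since $\p_+$ is abelian, any two roots in $\Phi_n^+$ have nonnegative inner product. If two distinct singular roots had positive inner product, their difference would be a compact root orthogonal to $\la$. This proves the first claim. Equivalent roots lie in the same simple factor, so for the second claim we may assume that $\g$ is simple.

Suppose all roots have the same length, say $|\al|^2=2$, and let $\be$ be nonsingular. Then $|\bar\be|^2=2-i/2$, where $i$ is the number of singular roots not orthogonal to $\be$. If $\sigma_1,\sigma_2,\sigma_3$ were three such roots, then $\be-\sigma_1-\sigma_2-\sigma_3$ would be a root. It would have degree $-2$ in the grading $\p_-\oplus\fk\oplus\p_+$, which is impossible. So $|\bar\be|^2\in\{2,\frac32,1\}$. If $\bar\be'=c\bar\be$, then $c$ is rational and $c^2$ is a quotient of two of these three numbers. Hence $c=\pm1$, and the claim follows.

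Let $\g_0=\mathfrak{sp}(2r,\R)$. Then $\Phi_n^+=\{e_i+e_j:i\le j\}$, and the coordinates $\la_i$ are distinct. The projection of $e_i$ is zero if $\la_i=0$. Otherwise it is $\pm f_{|\la_i|}$, where the vectors $f_m$, $m>0$, are linearly independent. A nonsingular root which projects to a multiple of $f_m$ is either $2e_i$, or $e_i+e_j$ with $\la_j=0$, where $|\la_i|=m$. In both cases $|\sca{\la,\be^\vee}|=m$. The other nonsingular roots are short and project to $\pm f_m\pm f_{m'}$ with $m\ne m'$. Two such vectors are proportional only if they agree up to sign.

Finally let $\g_0=\mathfrak{so}(2,2r-1)$. Then $\Phi_n^+=\{e_0,\,e_0\pm e_i\}$ and $\la_1>\dots>\la_{r-1}>0$, so at most one root is singular. If none is, every class has one element. If $e_0$ is singular, the nonsingular classes are $\{e_0+e_i,e_0-e_i\}$, with values $\sca{\la,\be^\vee}=\pm\la_i$. If $e_0\mp e_i$ is singular, the only class with more than one element is $\{e_0,e_0\pm e_i\}$, and both values are $2\la_0$. \qed

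We view the center of $U(\g)$ as the algebra of Weyl invariant polynomials on $\ft^*$. Thus $\phi(\xi)=\sca{\xi,\xi}-|\la|^2$. Let $I$ be the ideal of central elements which vanish at $\la$. On the line $\la+\C\be$, every invariant polynomial is invariant under $s_\be$, and so it is a polynomial in $\phi$. For $z\in I$ we can therefore write
\begin{equation}\label{line}
z=\phi\,g_{z,\be}(\phi)\quad\text{on }\la+\C\be,
\end{equation}
with a polynomial $g_{z,\be}$. Put $c_\be(z)=g_{z,\be}(0)$.

\begin{lemma}\label{separate}
There is $z\in I$ such that $c_\be(z)\ne c_{\be'}(z)$ whenever $\be$ and $\be'$ are not equivalent.
\end{lemma}

\prf It suffices to show that the linear forms $c_\be$ and $c_{\be'}$ on $I$ are different. The number $c_\be(z)=\lim_{u\to0}z(\la+u\be)/\phi(\la+u\be)$ depends only on the $2$-jet of $z$ at $\la$. The stabilizer $W_\la$ of $\la$ in the Weyl group is generated by the reflections in the singular roots. By interpolation and averaging, every $W_\la$-invariant polynomial has the same $2$-jet at $\la$ as some Weyl invariant one.

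For a singular root $\sigma$, take the polynomial $\sca{\xi,\sigma}^2$. It gives $c_\sigma\ne0$ and $c_\be=0$ for all $\be\ne\sigma$. For $\zeta$ orthogonal to the singular roots, take $\sca{\xi-\la,\zeta}$. It gives $c_\be=\sca{\bar\be,\zeta}/(2\sca{\la,\be})$ for nonsingular $\be$. These polynomials separate inequivalent roots. \qed

\begin{theorem}\label{vanishing}
Let $\pi$ be an irreducible admissible $(\g,K)$-module with $\pi(\phi)=0$ and
$$
\Hom_K(\wedge^q\p_+\otimes\tau,\pi)=0\quad\text{for all }q.
$$
Put $n_\be(\pi)=\dim\Hom_K(V_\be,\pi)$. Then $\sum_{\be\in\mathcal C}n_\be(\pi)=0$ for every equivalence class $\mathcal C$.
\end{theorem}

\prf We work with $\g$-modules which are sums of weight spaces for characters of the maximal torus of $K$. Projectives in this category are obtained by inducing such characters from $\ft$, and Koszul resolutions show that every module has finite projective dimension. Let $\n_c$ be the sum of the positive root spaces in $\fk$. By Kostant's theorem \cite{Kos}, the weight space $H^*(\n_c,\pi)_\xi$ is finite dimensional and involves only the $K$-type $\pm[e^\xi]$. Its Euler characteristic is $\dim\Hom_K([e^\xi],\pi)$.

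\medskip\noindent
\emph{Step 1: a chain of Verma modules.}
Join $P_0=\Phi^+$ to $P_n=\Phi_c^+\cup(-\Phi_n^+)$ by a minimal gallery of positive systems. Then $P_j=s_{\be_j}P_{j-1}$ with $\be_j$ simple in $P_{j-1}$, and $\be_1,\dots,\be_n$ is an enumeration of $\Phi_n^+$. Let $M_j$ be the Verma module for $P_j$ with highest weight $\xi_j=\eta+\be_1+\dots+\be_j$. It has infinitesimal character $\la$.

We have $\Ext^*(M_0,\pi)=H^*(\n_c\oplus\p_+,\pi)_\eta$. By the Hochschild--Serre spectral sequence and Kostant's theorem, this vanishes if $\tau$ does not occur in $H^*(\p_+,\pi)$. That is guaranteed by the hypothesis. The same argument applies to $M_n$, because $\xi_n=\eta+2\rho_n$ and $\wedge^*\p_-\otimes\wedge^n\p_+\cong\wedge^*\p_+$. Thus
\begin{equation}\label{ends}
\Ext^*(M_0,\pi)=\Ext^*(M_n,\pi)=0.
\end{equation}

Let $\fu_j$ be the sum of the root spaces for $P_{j-1}\cap P_j$. It is the nilradical of a parabolic subalgebra with Levi factor $\fl_j=\ft\oplus\C e_+\oplus\C e_-$, where $e_\pm$ are root vectors for $\pm\be_j$. Put
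$$
\CY_j=U(\g)\otimes_{U(\ft\oplus\fu_j)}\C_{\xi_j},\qquad
Y_j^i=\Ext^i(\CY_j,\pi)=H^i(\fu_j,\pi)_{\xi_j}.
$$
The spectral sequence for the subalgebra $\n_c\subset\fu_j$ shows that $Y_j^*$ is finite dimensional. Its Euler characteristic is
\begin{equation}\label{euler}
\begin{aligned}
\chi(Y_j)&=\dim\Hom_K\Big(\Big[e^{\xi_j}\prod_{i<j}(1-e^{-\be_i})\prod_{i>j}(1-e^{\be_i})\Big],\pi\Big)\\
&=(-1)^{j-1}n_{\be_j}(\pi).
\end{aligned}
\end{equation}

The module $\CY_j$ is parabolically induced from $L=U(\fl_j)\otimes_{U(\ft)}\C_{\xi_j}$. The center of $U(\g)$ acts on it through the Harish-Chandra map to the center of $U(\fl_j)$. After the shift by the half sum of the roots in $\fu_j$, the center $\ker\be_j$ of $\fl_j$ acts on $L$ by $\la$. So the action of a central element depends only on its restriction to $\la+\C\be_j$. By (\ref{line}), each $z\in I$ acts on $\CY_j$ as $\phi\,g_{z,\be_j}(\phi)$.

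Let $y$ be the generator of $L$. Then $\phi y$ is a linear combination of $y$ and $e_+e_-y$, with nonzero second coefficient. The first coefficient is zero, since $\phi$ kills the quotient $M_j$, in which $e_-y=0$. Hence $L$ is free over $\C[\phi]$, with basis $e_+^iy$ for $i\ge0$ and $e_-^iy$ for $i\ge1$. In $L/\phi L$, the vectors $e_-^iy$ with $i\ge1$ span a submodule, generated by a vector of weight $\xi_{j-1}$ which is killed by $e_+$. Inducing, we see that $\phi$ is injective on $\CY_j$, and that $B_j=\CY_j/\phi\CY_j$ fits into an exact sequence
\begin{equation}\label{ses}
0\to M_{j-1}\to B_j\to M_j\to0.
\end{equation}

A central element acts in the same way on $Y_j^*$ through either argument of $\Ext$. As $\pi(\phi)=0$, the ideal $I$ kills $Y_j^*$. If $I$ does not kill $\pi$, then some element of $I$ acts on $\pi$ as a nonzero scalar. In that case all $Y_j^*$ vanish, and the theorem follows from (\ref{euler}). So we may assume $I\pi=0$.

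\medskip\noindent
\emph{Step 2: an additive invariant.}
Take $z$ as in Lemma \ref{separate}. Let $t$ be an indeterminate and put $f=z-t\phi$. From now on our modules carry a commuting action of $\C[t]$, and $\Ext$ is taken in this category. We write $M[t]=M\otimes\C[t]$. The element $f$ kills $\pi[t]$, $M_j[t]$ and $B_j[t]$. For a module $M$ killed by $f$, let $A^i(M)$ be the $i$-th extension group of $M$ by $\pi[t]$, computed in the full subcategory of modules killed by $f$.

The symbol of $\phi$ is a nonzero element of the domain $S(\g/\ft)$. So $f$ is injective on the projective modules. Their quotients by $f$ are projective in the subcategory. This has two standard consequences. First, if $f$ is injective on $N$, then $A^i(N/fN)=\Ext^i(N,\pi[t])$. Second, the change of rings spectral sequence has two rows. For $M$ killed by $f$, it gives an exact sequence of $\C[t]$-modules, natural in $M$:
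\begin{equation}\label{period}
\cdots\to A^{i-2}(M)\to A^i(M)\to\Ext^i(M,\pi[t])\to A^{i-1}(M)\to\cdots.
\end{equation}
In particular $A^{i-2}(M)\cong A^i(M)$ naturally for large $i$.

Call $M$ \emph{small} if $A^i(M)$ is finite dimensional for large $i$. For such $M$ and $c\in\C$ put
$$
h_c(M)=\dim A^{2i}(M)_c-\dim A^{2i+1}(M)_c\qquad(i\gg0),
$$
where the subscript denotes the generalized $c$-eigenspace of $t$. If two terms of a short exact sequence $0\to M'\to M\to M''\to0$ are small, then so is the third. Moreover $h_c$ is additive. Indeed, by the long exact sequence, the failure of additivity is the difference of the dimensions of the kernels of $A^i(M'')_c\to A^i(M)_c$ in two successive even degrees. This difference is zero by the naturality of the periodicity.

By (\ref{ends}), (\ref{period}) and induction on $i$, all the groups $A^i(M_0[t])$ and $A^i(M_n[t])$ vanish.

\medskip\noindent
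\emph{Step 3: the invariant of $B_j[t]$.}
Write $g=g_{z,\be_j}(\phi)$ and $c_j=c_{\be_j}(z)$. On $\CY_j[t]$ we have $f=\phi(g-t)$, and both factors are injective. Put $\CY'=\CY_j[t]/(g-t)\CY_j[t]$. There is an exact sequence
$$
0\to\CY'\xrightarrow{\ \phi\ }\CY_j[t]/f\CY_j[t]\to B_j[t]\to0.
$$
The groups $A^i$ of the middle term are $Y_j^i[t]$, and these vanish for large $i$. So $A^{i+1}(B_j[t])\cong A^i(\CY')$ for large $i$.

Since $g-t$ kills $\CY'$ and $\phi$ kills $\pi$, the element $t$ acts on $A^i(\CY')$ as the scalar $c_j$. Likewise $g-t$ acts on $Y_j^i[t]$ as $c_j-t$, which is injective with cokernel $Y_j^i$. It follows that $\Ext^i(\CY',\pi[t])\cong Y_j^{i-1}$. Now (\ref{period}) shows inductively that all $A^i(\CY')$ are finite dimensional. The alternating sum of dimensions in (\ref{period}) telescopes and gives $h_{c_j}(\CY')=-\chi(Y_j)$. Thus $B_j[t]$ is small, and
$$
h_c(B_j[t])=\begin{cases}\chi(Y_j)&\text{if }c=c_j,\\ 0&\text{otherwise.}\end{cases}
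$$

By (\ref{ses}) and induction, all $M_j[t]$ are small, and $h_c(B_j[t])=h_c(M_{j-1}[t])+h_c(M_j[t])$. Multiply by $(-1)^{j-1}$, sum over $j$ and use (\ref{euler}). We get
$$
\sum_{j:\ c_j=c}n_{\be_j}(\pi)=h_c(M_0[t])\pm h_c(M_n[t])=0
$$
for every $c\in\C$. By the choice of $z$, each equivalence class is a union of sets $\{\be_j:c_j=c\}$. \qed

The individual numbers $n_\be(\pi)$ need not vanish, even for unitary $\pi$. Let $G=\mathrm{Sp}(4,\R)$ and $\la=(1,0)$, and write $[a,b]$ for the $K$-type of highest weight $(a,b)$. Then
\begin{align*}
\wedge^*\p_+\otimes\tau&=[-1,-1]+[1,-1]+[2,0]+[2,2],\\
V_{2e_1}&=[1,-1]-[2,0]-[1,1]+[2,2],\\
V_{e_1+e_2}&=[0,0]-[2,0]+[1,1]+[2,2].
\end{align*}
The unitary lowest weight module with $K$-types $[2i+1,1]$, $i\ge0$, has infinitesimal character $\la$. It satisfies the hypothesis of the theorem, with $n_{2e_1}=-1$ and $n_{e_1+e_2}=1$.

\section{Holomorphic torsion}

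\subsection{Torsion and $L^2$-torsion}

Let $\det'(\Delta_q)$ be the first nonzero Taylor coefficient of $\det(\Delta_q+z)$ at $z=0$. This is the regularized product of the nonzero eigenvalues. With the convention of \cite{D11}, the \emph{holomorphic torsion} of $E$ is
$$
T=\prod_{q=0}^n{\det}'(\Delta_q)^{q(-1)^{q+1}}.
$$
It is positive if $\omega$ is unitary, and a nonzero complex number in general.

Put $\theta=\sum_\be\theta_\be$. By Lemma \ref{split}, this is the contribution of the elements of finite order to $\sum_qq(-1)^{q+1}\tr e^{-t\Delta_q}$.

\begin{lemma}\label{large}
There is a constant $\theta_\infty$ with $\theta(t)=\theta_\infty+O(t^{-1/2})$ as $t\to\infty$.
\end{lemma}

\prf In Proposition \ref{ell}, move the contour to $\Re v=0$. If there is a pole at $v=0$, take half its residue and a principal value. The poles which are met satisfy $|v|\le|\nu_\be|$, so their residues are constant or exponentially decreasing in $t$. The remaining integral is $O(t^{-1/2})$. In the case of a principal value, the polar part drops out because $e^{tv^2}$ is even. \qed

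Define $T^{(2)}$ by
$$
\log T^{(2)}=-\frac d{dw}\Big|_{w=0}\frac1{\Ga(w)}\int_0^1t^{w-1}(\theta(t)-\theta_\infty)\,dt
-\int_1^\infty(\theta(t)-\theta_\infty)\,\frac{dt}t.
$$
If $\Ga$ is torsion-free, only the identity contributes to $\theta$. Then $T^{(2)}$ is the holomorphic $L^2$-torsion of the bundle given by $\tau$, defined as in \cite{D11}, raised to the power $\dim\omega$. In general it includes the contributions of the orbifold strata.

By Lemma \ref{large}, the function $\prod_\be\mathcal D_\be(z)$ is holomorphic for $\Re z>0$. Writing $\theta=\theta_\infty+(\theta-\theta_\infty)$ and using dominated convergence, we find
\begin{equation}\label{L2}
\prod_\be\mathcal D_\be(z)\sim T^{(2)}z^{\theta_\infty}\qquad(z\downarrow0).
\end{equation}

\subsection{The zeta function at zero}

For $[\ga]\in\CE(\Ga)$ put
$$
\Theta(\ga)=\frac1{|W_\ga|\,\varpi_\ga(\rho_\ga)\,D_\ga}
\sum_{w\in W_K}\epsilon(w)\,\varpi_\ga(w\la)\,k^{w\la-\rho}\,e^{-|w\la(\tilde a)|},
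$$
and define
$$
Z(s)=\exp\Big(-\sum_{[\ga]\in\CE(\Ga)}\ind(\ga)\,\tr\omega(\ga)\,\Theta(\ga)\,e^{-s\,l_\ga/|b_\ga|}\Big).
$$
For example, suppose that all $\nu_\be$ are negative, as for the holomorphic discrete series, and that $\ga$ is regular. Then Weyl's character formula gives
$$
\Theta(\ga)=\frac{\tr\tau(\tilde\ga)}{\det(1-\tilde\ga\mid\p_-)}.
$$

Let $n_\be=N_\be(|\nu_\be|)$ be the virtual dimension of the generalized kernel of $\Delta_{V_\be}$, and let $\chi=\chi(X_\Ga,E)$. By Theorem \ref{selberg}, the order of $Z_\be$ at $|\nu_\be|$ is
\begin{equation}\label{orders}
m_\be=\begin{cases}
n_\be+\chi&\text{if }\nu_\be>0,\\
2n_\be+\chi&\text{if }\nu_\be=0,\\
n_\be&\text{if }\nu_\be<0.
\end{cases}
\end{equation}

\begin{theorem}\label{main}
Let $\Ga$ be a uniform lattice in $G$, let $\tau$ be an irreducible representation of $K$, and let $\omega$ be a finite dimensional representation of $\Ga$. The series defining $Z(s)$ converges absolutely for $\Re s\gg0$, and $Z$ extends to a meromorphic function on $\C$. As $s\to0$,
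$$
Z(s)=c\,\frac T{T^{(2)}}\,s^m\,\big(1+O(s)\big),
$$
where
$$
m=\sum_{\be\in\Phi_n^+}m_\be,\qquad
c=\prod_{\nu_\be\ne0}|\sca{\la,\be^\vee}|^{m_\be}\prod_{\nu_\be=0}|\be|^{-m_\be}.
$$
If $\omega$ is unitary and no root is singular, then
$$
m=\sum_qq(-1)^{q+1}\dim H^q(X_\Ga,E)+\chi\cdot\#\{\be:\nu_\be>0\}.
$$
\end{theorem}

\prf If $w\be=b_\ga$, then $|\be|=|b_\ga|$ and $w\la(\tilde a)=\nu_\be l_\ga$. Hence
$$
Z(s)=\prod_{\be\in\Phi_n^+}Z_\be\Big(|\nu_\be|+\frac s{|\be|}\Big).
$$
Convergence and continuation follow from Theorem \ref{selberg}. Let $a_\be$ be the leading Laurent coefficient of $Z_\be$ at $|\nu_\be|$. Then $Z$ has order $m$ at zero, and its leading coefficient is $\prod_\be a_\be|\be|^{-m_\be}$.

By Lemma \ref{split} and (\ref{detformula}),
$$
\prod_\be Z_\be\Big(\sqrt{z+\nu_\be^2}\Big)=\frac{\prod_q\det(\Delta_q+z)^{q(-1)^{q+1}}}{\prod_\be\mathcal D_\be(z)}.
$$
This holds for $z\gg0$, and so for $\Re z>0$ by continuation. Let $z\downarrow0$. The difference $\sqrt{z+\nu_\be^2}-|\nu_\be|$ is asymptotic to $z/(2|\nu_\be|)$ if $\nu_\be\ne0$, and it equals $\sqrt z$ otherwise. Comparing leading coefficients by means of (\ref{L2}), we get
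$$
\prod_\be a_\be\prod_{\nu_\be\ne0}(2|\nu_\be|)^{-m_\be}=\frac T{T^{(2)}}.
$$
Since $2|\nu_\be|/|\be|=|\sca{\la,\be^\vee}|$, this gives the value of $c$. The last assertion follows from (\ref{orders}), Lemma \ref{split} and Hodge theory. \qed

\begin{theorem}\label{acyclic}
In the situation of Theorem \ref{main}, assume that $0$ is not an eigenvalue of any $\Delta_q$. For unitary $\omega$ this means $H^*(X_\Ga,E)=0$. Then $Z$ is holomorphic and nonzero at $s=0$, and
$$
Z(0)=\frac T{T^{(2)}}.
$$
\end{theorem}

\prf Let $\mathcal H$ be the space of right $K$-finite smooth functions $f:G\to V_\omega$ which satisfy $f(\ga g)=\omega(\ga)f(g)$ and are killed by a power of $\phi$. The generalized kernel of $\Delta_V$ is $(\mathcal H\otimes V)^K$. So $\mathcal H$ is an admissible $(\g,K)$-module, and by assumption $(\mathcal H\otimes\wedge^q\p_+\otimes\tau)^K=0$ for all $q$.

Consider the submodule generated by the isotypic components dual to the finitely many $K$-types which occur in the $V_\be$. It is admissible and finitely generated, so it has finite length. Let $\pi_1,\dots,\pi_r$ be the contragredients of its composition factors. Each $\pi_i$ satisfies the hypotheses of Theorem \ref{vanishing}, and $n_\be=\sum_in_\be(\pi_i)$. Thus $\sum_{\be\in\mathcal C}n_\be=0$ for every equivalence class $\mathcal C$.

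We also have $\chi=0$. By (\ref{orders}), $m_\be=0$ for singular $\be$, and $\sum_{\be\in\mathcal C}m_\be=0$ for every class of nonsingular roots. By Lemma \ref{roots}, the number $|\sca{\la,\be^\vee}|$ is constant on each class. Therefore $m=0$ and $c=1$ in Theorem \ref{main}. \qed

We end with a remark on the exponent $l_\ga/|b_\ga|$. If it is replaced by the length $l_\ga$, then Theorem \ref{main} holds by the same proof, with $c=\prod_{\nu_\be\ne0}(2|\nu_\be|)^{m_\be}$. Theorem \ref{acyclic} then still holds when every simple factor of $\g$ has only one root length. For the other groups our proof needs the weight $1/|b_\ga|$. Without it, each occurrence among the $\pi_i$ of the module described at the end of Section 3 would contribute a factor $1/\sqrt2$ to $c$. We do not know whether that module occurs for some acyclic bundle.

\end{document}
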